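\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\SS{\mathbb{S}}
\def\cN{\mathcal{N}}
\def\hr{\hat r}
\def\hs{\hat s}
\def\psum{\sideset{}{'}\sum}
\def\qedclaim{\hfill$\triangle$\smallskip}

\title{Asymptotic enumeration of graphs of growing genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find an asymptotic equivalent for the number of labelled graphs with $n$ vertices that embed in the orientable surface of genus $g$, valid for every $g=o(n)$. When $g\to\infty$ it reads
$$c\,n^{-7/2}\,(Bn^5/g)^{g/2}\,e^{g\Phi(\sqrt{g/n})}\,\gamma^n n!,$$
where $c$ and $B$ are constants, $\Phi$ is analytic, and $\gamma\approx27.23$ is the planar growth constant. The expression remains correct up to a bounded factor when $g$ is a small multiple of $n$.

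In this range, the known fixed-genus formula holds exactly when $g=o(n^{1/3})$, and the growth constant equals $\gamma$ exactly when $g=o(n/\log n)$.
\end{abstract}

\section{Introduction and statement of main results}

Let $a_n^{(g)}$ be the number of simple graphs on $\{1,\dots,n\}$ that embed in the orientable surface $\SS_g$ of genus $g$. Chapuy, Fusy, Gim\'enez, Mohar and Noy~\cite{CFGMN}, and also Bender and Gao~\cite{BG}, proved that for every fixed $g$
\begin{equation}\label{eq:fixed}
a_n^{(g)}\sim c^{(g)}n^{5(g-1)/2-1}\gamma^n n!,
\end{equation}
where $\gamma\approx27.23$ is the constant found by Gim\'enez and Noy~\cite{GN} for planar graphs. One may ask what becomes of this estimate when the surface grows with the graph.

To our knowledge, only the exponential order has been studied. McDiarmid and Saller~\cite{MS} showed that $(a_n^{(g)}/n!)^{1/n}\to\gamma$ if $g=o(n/\log^3n)$, and that this convergence fails unless $g=o(n/\log n)$. For $g=O(n)$ they determined $a_n^{(g)}$ up to a factor $e^{O(n)}$. Among related results for maps, Budzinski and Louf~\cite{BL} counted triangulations of linear genus up to a factor $e^{o(n)}$, and asymptotic equivalents are known for maps with one face (see~\cite{EFLW}).

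In this paper we obtain an equivalent for $a_n^{(g)}$ throughout the sublinear range. The cases $g\le1$ are covered by~\eqref{eq:fixed}.

\begin{theorem}\label{thm:main}
There are a constant $\delta>0$ and a real analytic function $\Phi$ on $[0,\sqrt\delta]$ such that, uniformly for $2\le g\le\delta n$,
$$
a_n^{(g)}=c^{(g)}n^{5(g-1)/2-1}\gamma^n n!\;\exp\Bigl(g\,\Phi\bigl(\sqrt{g/n}\bigr)\Bigr)\Bigl(1+O\bigl((g/n)^{1/4}+n^{-1/6}\bigr)\Bigr).
$$
We have $\Phi(0)=0$ and $\Phi'(0)=-\varphi$, with $\varphi\approx3.78$. The constant $c^{(g)}$ is that of~\eqref{eq:fixed}, and $c^{(g)}\sim c\,(B/g)^{g/2}$ as $g\to\infty$, with $c>0$ and $B\approx8.9\cdot10^6$.
\end{theorem}

We take $\delta$ so small that the error term is at most $1/2$ in absolute value.

\begin{corollary}\label{cor:main}
Let $g=g(n)\le\delta n$.
\begin{enumerate}
\item[(i)] Estimate~\eqref{eq:fixed} holds if and only if $g=o(n^{1/3})$. If $g/n^{1/3}\to t<\infty$, the ratio of its left side to its right side tends to $\exp(-\varphi t^{3/2})$.
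\item[(ii)] If $g\log n/n\to t<\infty$, then $(a_n^{(g)}/n!)^{1/n}\to\gamma e^{2t}$.
\item[(iii)] If $g/n\to\theta>0$, then $\bigl(a_n^{(g)}/(n!\,n^{2g})\bigr)^{1/n}\to\gamma\,(B/\theta)^{\theta/2}e^{\theta\Phi(\sqrt\theta)}$.
\end{enumerate}
\end{corollary}

Part (ii) closes the gap between the two thresholds of~\cite{MS} for orientable surfaces. We do not treat non-orientable surfaces, nor graphs with a prescribed number of edges; for fixed genus both are covered in~\cite{CFGMN}.

The route from maps to graphs, through quadrangulations and 3-connected components, is that of \cite{BGRW,CFGMN,BG}. So is the device of cutting along short non-contractible curves. Three further ingredients are needed when the genus grows.

The first is a singular expansion for the series of maps whose error term is uniform in $g$. We derive it from the recurrence of Carrell and Chapuy~\cite{CC} by a Liouville--Green change of variable. The new variable corresponds to the instanton action that physicists use to predict the large-genus behaviour of matrix models~\cite{MSW}.

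The second is topological. The proofs of~\eqref{eq:fixed} use the theorem of Robertson and Vitray~\cite{RV} that face-width $2g+3$ forces uniqueness of the embedding. Mohar~\cite{Mo} and Seymour and Thomas~\cite{ST} lowered this bound to order $\log g/\log\log g$, which still grows with $g$. We localize their use of induced non-separating cycles and show that face-width $3$ is enough, unless some $h$ handles are carried by only $O(h)$ edges. This last event is rare.

The third is an anti-concentration bound coming from the planar blocks of a graph. It allows us to estimate all error terms at a single real point, with no analytic continuation.

Section~\ref{sec:sing} gives the tools for extracting coefficients, and Section~\ref{sec:maps} deals with maps. Theorem~\ref{thm:main} and its corollary are proved in Section~\ref{sec:graphs}. Section~\ref{sec:random} draws consequences for random graphs.

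\section{Singularity analysis with a growing exponent}\label{sec:sing}

Throughout, $C$ and $c$ are positive constants that may change from line to line. They never depend on $n$ or $g$, and neither do the constants in $O(\cdot)$ and $\asymp$. We write $f_1\preceq f_2$ if $f_2-f_1$ has non-negative coefficients. Series of graphs are exponential in the vertices.

Let $C_0(x)$ and $G_0(x)=e^{C_0(x)}$ count connected and arbitrary planar graphs, and let $F(x)=xC_0'(x)$. A \emph{network} is a graph with two ordered unlabelled poles that becomes 2-connected and planar when the poles are joined; a single edge is allowed. Let $D(z)$ count networks. Put $\rho=1/\gamma$, $\nu=C_0(\rho)$, $R=F(\rho)\approx0.038191$, and write
$$x=\rho e^{-y}.$$
We use the following results of \cite{BGW,GN} (see also \cite[Section 4.3]{CFGMN}). We have $[x^n]F\asymp\gamma^nn^{-5/2}$ for $n\geq1$. The radius of convergence of $D$ is $R$. There are convergent expansions in $\sqrt y$ and in $Z=\sqrt{1-z/R}$,
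\begin{equation}\label{eq:planar}
F=R+F_2y+F_3y^{3/2}+\cdots,\qquad D=D_0+D_2Z^2+D_3Z^3+\cdots,
\end{equation}
with $F_2,D_2<0$. In particular $F,F',G_0,G_0'$ are bounded on $|x|\le\rho$.

\begin{lemma}[Uniform transfer]\label{lem:transfer}
Let $\lambda$ be real analytic near $0$, with $\lambda(0)=0$. Consider a family of power series $W(x)$ converging for $|x|<\rho$, each with its own parameters $\beta\ge5/2$ and $b>0$. Assume that, uniformly over the family and for $\Re y>0$:
\begin{enumerate}
\item[(a)] $W=b\,y^{-\beta}e^{2\beta\lambda(\sqrt y)}\bigl(1+O(\sqrt{|y|})\bigr)$ when $|y|$ is small enough;
\item[(b)] for each $\varepsilon>0$ there is $C$ such that $|W|\le b\,C^\beta$ when $\varepsilon\le|\Im y|\le\pi$.
\end{enumerate}
Then there is an analytic function $\Psi(\tau)=2\lambda'(0)\tau+O(\tau^2)$, depending only on $\lambda$, such that for $\beta/n$ small enough
$$
[x^n]W=b\,\frac{n^{\beta-1}}{\Gamma(\beta)}\,\gamma^n\,e^{\beta\Psi(\sqrt{\beta/n})}\bigl(1+O(\sqrt{\beta/n})\bigr).
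$$
Moreover $[x^n]W\asymp\sqrt\beta\,n^{-1}x_0^{-n}W(x_0)$ for some $x_0=\rho e^{-y_0}$ with $y_0\asymp\beta/n$.
\end{lemma}

\begin{proof}
Define $y_0$ by $ny_0/\beta=1-\sqrt{y_0}\,\lambda'(\sqrt{y_0})$. Then $\sqrt{y_0}=\tau+O(\tau^2)$ is an analytic function of $\tau=\sqrt{\beta/n}$. With $y=y_0(1+iv)$, Cauchy's formula gives
$$[x^n]W=\frac{\gamma^ny_0}{2\pi}\int_{|v|\le\pi/y_0}We^{ny}\,dv.$$
Fix a small $\varepsilon>0$. For $|v|\le\varepsilon/y_0$, the integrand equals
$$
b\,y_0^{-\beta}e^{ny_0+2\beta\lambda(\sqrt{y_0})}\cdot(1+iv)^{-\beta}e^{i\beta v}\,e^{\beta h(v)}\bigl(1+O(\sqrt{|y|})\bigr),
$$
where $h(0)=0$ and
$$h'(v)=\frac{i\sqrt y\,\lambda'(\sqrt y)}{1+iv}-i\sqrt{y_0}\,\lambda'(\sqrt{y_0}).$$
We have $|h'(v)|\le C\sqrt{y_0}\min(|v|,1)$. The second term of $h'$ is purely imaginary, so also $|\Re h'(v)|\le C\sqrt\varepsilon\,|v|/(1+v^2)$. Hence, for $\varepsilon$ small,
$$|h(v)|\le C\sqrt{y_0}\min(v^2,|v|),\qquad|\Re h(v)|\le\tfrac1{20}\log(1+v^2).$$

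Divide the integrand by the factor before the dot. Replacing $e^{\beta h}(1+O(\sqrt{|y|}))$ by $1$ then changes the integral by at most
$$
C\sqrt{y_0}\int_{\mathbb R}\bigl(1+\beta\min(v^2,|v|)\bigr)(1+v^2)^{-9\beta/20}\,dv=O\bigl(\sqrt{y_0/\beta}\bigr).
$$
By (b), the range $|v|>\varepsilon/y_0$ contributes $O((Cy_0)^{\beta-1})=O(\sqrt{y_0/\beta})$. The same bound holds for the corresponding tail of Laplace's integral
$$
\frac1{2\pi}\int_{\mathbb R}(1+iv)^{-\beta}e^{i\beta v}\,dv=\frac{\beta^{\beta-1}e^{-\beta}}{\Gamma(\beta)}\asymp\beta^{-1/2}.
$$
Both assertions follow, with $\Psi=k-1-\log k+2\lambda(\sqrt{y_0})$ and $k=ny_0/\beta=1+O(\tau)$.
\end{proof}

\begin{lemma}[Anti-concentration]\label{lem:smooth}
Let $U(x)=G_0(x)K(F(x))$, where $K$ has non-negative coefficients. For $0<y\le1$ and $n\ge1$,
$$[x^n]U\le C\bigl(y^{1/4}n^{-1/2}+n^{-2/3}\bigr)\,x^{-n}U(x),$$
where $C$ does not depend on $K$.
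\end{lemma}

\begin{proof}
Let $f_j=[x^j]F$. For $|\theta|\le\pi$, keeping the terms with $j\le\min(1/y,\pi/|\theta|)$ gives
$$
F(x)^2-|F(xe^{i\theta})|^2\ge2f_1x\sum_{j\ge1}f_{j+1}x^{j+1}(1-\cos j\theta)\ge c\min\bigl(\theta^2y^{-1/2},|\theta|^{3/2}\bigr).
$$
Therefore, for $m\ge1$,
$$\int_{-\pi}^\pi\bigl|F(xe^{i\theta})/F(x)\bigr|^{m-1}d\theta\le C\bigl(y^{1/4}m^{-1/2}+m^{-2/3}\bigr).$$
By linearity we may assume that $K(z)=z^m$, and $m\le n$ because $F(0)=0$. If $m\ge1$, then $|U'|\le Cm|F|^{m-1}$, and Cauchy's formula for $U'$ yields
$$n[x^n]U\le C\bigl(y^{1/4}m^{1/2}+m^{1/3}\bigr)x^{-n}U(x).$$
We conclude using $m\le n$. If $m=0$, then $U'$ is bounded and $n[x^n]U\le Cx^{-n}$.
\end{proof}

\section{Maps of growing genus via quadrangulations}\label{sec:maps}

Maps are cellular embeddings of connected multigraphs in oriented surfaces. A \emph{submap} is a connected subgraph with the induced rotation system. The \emph{face-width} of an embedding is the least number of points in which a non-contractible closed curve meets the graph.

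All quadrangulations are bipartite and coloured black and white. The quadrangulation of a map has a black vertex for each vertex, a white vertex for each face, and an edge for each corner. This correspondence is a bijection, and edges of the map become faces.

\subsection{Families of quadrangulations and their parametrization}

A map of positive genus is \emph{polyhedral} if its graph is simple and 3-connected and its face-width is at least $3$. Its faces are then bounded by induced cycles, any two of which meet in at most a vertex or an edge. A map is polyhedral if and only if its quadrangulation has no 2-cycle and no non-facial 4-cycle \cite{RV}, \cite[Section 5.5]{MT}.

A quadrangulation is \emph{near-irreducible} if its lift to the universal cover has no such cycle. Thus polyhedral maps correspond to near-irreducible quadrangulations without non-contractible cycles of length $2$ or $4$.

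Let $M_g(z,u)$ count rooted maps of genus $g$ by vertices and edges, with $M_0(z,0)=z$. For $g\geq1$, let $Q_g(z,u)$ count unrooted quadrangulations by black vertices and faces, each with weight $1/|\mathrm{Aut}|$. Let $S_g(z,w)$ count the near-irreducible ones in the same way. Writing $\vartheta=2u\,\partial_u$, we have $\vartheta Q_g=M_g$. We rely on three known facts.

\paragraph{Cores.} (\cite{BGRW}, \cite[Section 3]{CFGMN}, \cite[Section 2]{BG}.) A quadrangulation of positive genus arises from a unique near-irreducible one, its \emph{core}, by inserting planar pieces in the edges and faces. The core is isomorphic to a submap, embedded in the same way. Summing over the inserted pieces replaces the weight $w$ of each face by a series $H(z,u)$ with non-negative coefficients. In particular $Q_g(z,u)=S_g(z,H(z,u))$.

Define series $p,q$ by $zu=p(1-p-2q)$ and $u=q(1-2p-q)$, and let $\Delta=(1-2p-2q)^2-4pq$. With $N=1+3r+3s+2r^2+2s^2+rs$, the relation $w=H(z,u)$ is parametrized by
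\begin{equation}\label{eq:param}
\begin{gathered}
z=\frac{r(1+r)^2}{s(1+s)^2},\qquad w=\frac{s}{(1+r)^2},\qquad u=\frac{s(1+s)^2(1+r+s)}{N^2},\\
p=\frac{r(1+r)}N,\qquad q=\frac{s(1+s)}N,\qquad\Delta=\frac{(1+r)(1+s)(1+r+s-3rs)}{N^2}.
\end{gathered}
\end{equation}

\paragraph{Rationality.} (\cite{AG}; see also \cite[Section 3]{CC}.) We have $u^2M_0=pq(1-2p-2q)$. For $g\ge1$, the series $u^{2-2g}\Delta^{5g-3}M_g$ is a polynomial in $p,q$ of degree at most $6g-3$.

\paragraph{Recurrence.} (\cite{CC}.) For $g\geq1$,
\begin{equation}\label{eq:CC}
\begin{split}
(\vartheta+2)M_g={}&4(1+z)u(\vartheta+1)M_g+u^2(\vartheta+1)(\vartheta+2)(\vartheta+3)M_{g-1}\\
&+6u^2\sum_{i+j=g}(\vartheta+1)M_i\cdot(\vartheta+1)M_j .
\end{split}
\end{equation}
For $g=0$ the same holds with $M_{-1}=0$ and an extra term $2z$ on the right.

\medskip
We now set up local coordinates. Let $\eta=\log(s(1+s)^2)$, $\hr=1/(1+3r)$ and $\hs=1/(1+3s)$. At fixed $z$ we have $\partial_\eta r=\hr r(1+r)$ and $\partial_\eta s=\hs s(1+s)$, and~\eqref{eq:param} gives
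\begin{equation}\label{eq:ell}
\partial_\eta\log w=\ell:=\hr\hs(1+r+s-3rs)=\tfrac23(\hr+\hs)-\tfrac13,\qquad
\partial_\eta\log u=\frac{(1+r)(1+s)}{(1+r+s)N}\,\ell.
\end{equation}
For $z>0$, the function $\ell$ decreases with $\eta$ and has a simple zero $\eta_c(z)$. As $\eta$ increases to $\eta_c$, the variables $u$ and $w$ increase from $0$ to values $u_c(z)$ and $w_c(z)$. By Pringsheim's theorem, all the series above converge before that point. We have
\begin{equation}\label{eq:wc}
\frac{d\log w_c}{d\log z}=-\tfrac23(1-\hr)<0,\qquad w_c(R)=D_0,
\end{equation}
the last equality being the criticality of the network composition~\cite{BGW}.

Put $\zeta=\eta_c(z)-\eta$. A \emph{unit} is a real analytic function of $(z,\zeta)$ near $(R,0)$ that is positive at that point. Both $\Delta$ and $-\partial_\zeta u$ are $\zeta$ times a unit. Hence the formula
\begin{equation}\label{eq:xi}
\tfrac25\,\xi^{5/2}=\int_u^{u_c(z)}\frac{\sqrt\Delta}{2u^2}\,du
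\end{equation}
defines $\xi$ as $\zeta$ times a unit, and we may use $(z,\xi)$ as coordinates. With $\Theta=\xi\partial_\xi$ and the unit $\kappa=\sqrt{\Delta/\xi}\,/u$, we obtain
\begin{equation}\label{eq:theta}
\Delta=u^2\kappa^2\xi,\qquad\vartheta=-\kappa\,\xi^{-2}\Theta.
\end{equation}

\subsection{Singular expansions uniform in the genus}

From now on, a primed sum runs over $i+j=g$ with $i,j\ge1$. Define
$$
\sigma_1=1,\qquad\sigma_g=(5g-4)(5g-6)\sigma_{g-1}+\tfrac12\psum\sigma_i\sigma_j,\qquad\omega_g=\frac{\sigma_g}{5g-3}.
$$
This is the Painlev\'e I recursion for the map constants, and the next lemma is known~\cite{BGR}. We include the short proof.

\begin{lemma}\label{lem:sigma}
The ratio $\sigma_g/(25^g(g-1)!^2)$ has a positive limit. Consequently
$$\omega_g\asymp25^g\,g!^2g^{-3},\qquad\omega_{g-1}+\psum\omega_i\omega_j\le\omega_{g-1}+\frac Cg\psum\sigma_i\sigma_j=O(\omega_g/g^2).$$
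\end{lemma}

\begin{proof}
The numbers $\hat\sigma_g=\sigma_g/(25^{g-1}(g-1)!^2)$ satisfy
$$
\hat\sigma_g=\Bigl(1-\frac1{25(g-1)^2}\Bigr)\hat\sigma_{g-1}+\frac1{50(g-1)^2}\psum\binom{g-2}{i-1}^{-2}\hat\sigma_i\hat\sigma_j .
$$
Since $\sum_k\binom mk^{-2}\le3$, induction gives $\hat\sigma_g\le2$. The increments are thus $O(g^{-2})$, and the first term keeps $\hat\sigma_g$ away from $0$. The same formula gives the bound on the sums.
\end{proof}

\begin{lemma}[A priori bounds]\label{lem:crude}
There are at most $C^nn^{2g}$ rooted maps of genus $g$ with $n\ge1$ edges. In a fixed complex neighbourhood of $(z,\xi)=(R,0)$, the function $\xi^{5g-3}M_g$ is analytic and bounded by $C^g\omega_g$, for all $g\ge1$.
\end{lemma}

\begin{proof}
Fix $L\geq1$ and let $k_n=(2n+1)\sum_gL^{-2g}[u^n]M_g(1,u)$. For $1\le n\le L$, Equation~\eqref{eq:CC} gives
$$k_n\le8k_{n-1}+4k_{n-2}+6\sum_lk_lk_{n-2-l}.$$
So $k_n\le C^n$, with $C$ independent of $L$. Take $L=n$.

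By Euler's formula, $u^{2-2g}M_g$ is a power series in $zu$ and $u$. When both have modulus at most a small constant $\varepsilon$, it is bounded by
$$\sum_nC^nn^{2g}\varepsilon^{n+2-2g}\le C^g(2g)!.$$
Hence the polynomial $u^{2-2g}\Delta^{5g-3}M_g$ is at most $C^g(2g)!$ on a fixed small polydisc in $(p,q)$. Its degree is $O(g)$, so Cauchy's inequalities give a bound of the same form on every bounded set. Finally $(2g)!=O(\omega_g)$.
\end{proof}

\begin{proposition}[Rooted maps]\label{prop:maps}
Let $\kappa_0=\kappa(z,0)$. In a fixed complex neighbourhood of $(R,0)$, uniformly for $g\ge1$,
$$M_g=\frac{\kappa_0}{12}\,\omega_g\,\xi^{3-5g}\bigl(1+O(\xi)\bigr).$$
\end{proposition}

\begin{proof}
Differentiating the formula for $M_0$ gives $u^2(\vartheta+1)M_0=pq$. Also $1-4(1+z)u-12pq=\Delta$. So~\eqref{eq:CC} becomes
\begin{equation}\label{eq:ode}
\Delta(\vartheta+1)M_g+M_g=u^2(\vartheta+1)(\vartheta+2)(\vartheta+3)M_{g-1}+6u^2\psum(\vartheta+1)M_i\cdot(\vartheta+1)M_j.
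\end{equation}
Substitute~\eqref{eq:theta} and divide by $-u^2\kappa^3/\xi$:
\begin{equation}\label{eq:ode2}
(\Theta+\alpha)M_g=\xi^{-5}(\Theta^3+\alpha_2\Theta^2+\alpha_1\Theta+\alpha_0)M_{g-1}-\frac6{\kappa^3\xi^3}\psum(\kappa\Theta-\xi^2)M_i\cdot(\kappa\Theta-\xi^2)M_j.
\end{equation}
Here $\alpha$ and the $\alpha_k$ are analytic and independent of $g$. At $\xi=0$, the function $\alpha$ vanishes and the cubic operator is $\Theta(\Theta-2)(\Theta-4)$.

\smallskip\noindent{\bf Leading terms.} Let $\mu_g=(5g-3)[\xi^{3-5g}]M_g$. We have
$$(\vartheta+1)M_0=\frac{1-4(1+z)u}{12u^2}-\frac{\kappa^2\xi}{12}.$$
So for $g=1$ the coefficient of $\xi^{-3}$ in~\eqref{eq:ode} gives $\mu_1=\kappa_0/12$. For $g\ge2$, Equation~\eqref{eq:ode2} gives
$$\mu_g=(5g-4)(5g-6)\mu_{g-1}+\frac6{\kappa_0}\psum\mu_i\mu_j.$$
Hence $\mu_g=\kappa_0\sigma_g/12$.

\smallskip\noindent{\bf Normal form.} Define a unit $\psi$ by $\Theta\psi/\psi=(\alpha-\alpha_2-6)/2$ and $\psi(z,0)=\kappa_0/12$. This is possible because $\alpha-\alpha_2-6$ vanishes at $\xi=0$. Put $M_g=\psi Y_g$ and $\bar\alpha=\alpha+\Theta\psi/\psi$.

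In terms of $Y_g$, the operator on the left of~\eqref{eq:ode2} is $\Theta+\bar\alpha$, and the coefficient of $\Theta^2$ on the right is $\bar\alpha-6$. On the other hand,
$$(\Theta+\bar\alpha)\,\xi^{-5}\Theta(\Theta-1)=\xi^{-5}\bigl(\Theta^3+(\bar\alpha-6)\Theta^2+(5-\bar\alpha)\Theta\bigr).$$
Taking a unit $\chi$ with $\Theta\chi=\bar\alpha\chi$, we obtain
\begin{equation}\label{eq:normal}
\Theta\Bigl[\chi\cdot\bigl(Y_g-\xi^{-5}\Theta(\Theta-1)Y_{g-1}\bigr)\Bigr]=\xi^{-5}L_1Y_{g-1}+\xi^{-3}\psum L_2Y_i\cdot L_3Y_j.
\end{equation}
The operators $L_1,L_2,L_3$ have order at most one in $\Theta$, with analytic coefficients independent of $g$.

\smallskip\noindent{\bf Induction.} Write $\xi^{5g-3}Y_g=f_g=\sum_{k\ge0}f_{g,k}\xi^k$, so that $f_{g,0}=\omega_g$. For $f=\sum f_k\xi^k$, let $\|f\|=\sum|f_k|\varrho^k$, and let $\|f\|_g$ be the same sum restricted to $k\le g$. Both are submultiplicative. Put $n_g=\|f_g\|/\omega_g\ge1$.

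Lemma~\ref{lem:crude} gives $|f_{g,k}|\le C^{g+k}\omega_g$. So for $\varrho$ below a fixed threshold,
\begin{equation}\label{eq:tail}
\sum_{k>g}k\,|f_{g,k}|\varrho^k\le2^{-g}\omega_g .
\end{equation}
The constants below do not depend on such $\varrho$, nor on $z$. By~\eqref{eq:tail} we have $\|\Theta f_i\|\le(i+1)\|f_i\|$. Thus the right side of~\eqref{eq:normal}, multiplied by $\xi^{5g-3}$, has norm at most
$$C\Bigl(g\,\omega_{g-1}n_{g-1}+\psum\sigma_i\sigma_jn_in_j\Bigr)\le C\,\frac{\omega_g}g\,\max_{i<g}n_i^2.$$

On the left of~\eqref{eq:normal}, the outer $\Theta$ multiplies the coefficient of $\xi^{3-5g+k}$ by $3-5g+k$. For $k\le g$ this has modulus at least $g$. Inverting $\Theta$ on these coefficients and dividing by $\chi$, we get
$$
\sum_{k\le g}\bigl|f_{g,k}-(5g-8-k)(5g-7-k)f_{g-1,k}\bigr|\varrho^k\le C\,\frac{\omega_g}{g^2}\max_{i<g}n_i^2.
$$
For $g\ge2$ and $k\le g$,
$$
0\le(5g-8-k)(5g-7-k)\,\frac{\omega_{g-1}}{\omega_g}\le\frac{(5g-7)(5g-3)}{(5g-4)(5g-6)}\le1.
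$$
Together with~\eqref{eq:tail}, this yields
$$n_g\le n_{g-1}+C_1g^{-2}\max_{i<g}n_i^2.$$
Choose $g_0$ with $9C_1\sum_{g>g_0}g^{-2}\le1$. Then choose $\varrho$ so small that $n_g\le2$ for $g\le g_0$. By induction $n_g\le3$ for all $g$, whence $|f_g-\omega_g|\le2\omega_g|\xi|/\varrho$ for $|\xi|\le\varrho$.
\end{proof}

\begin{corollary}[Unrooted quadrangulations]\label{cor:Q}
For $g\ge2$, the function $Q_g$ continues analytically to the part $\Re\xi>0$ of a fixed neighbourhood of $(R,0)$. There, uniformly in $g$,
$$Q_g=\frac{\omega_g}{60(g-1)}\,\xi^{5-5g}\bigl(1+O(\xi)\bigr).$$
\end{corollary}

\begin{proof}
By~\eqref{eq:theta},
$$\partial_\xi Q_g=-\xi M_g/\kappa=-\tfrac1{12}\omega_g\xi^{4-5g}(1+O(\xi)).$$
Fix a small $\varrho>0$. At $\xi=\varrho$ and for complex $z$ close to $R$, the real point $(|z|,|u|)$ has $\xi$-coordinate in $[\varrho/2,2\varrho]$. So the series $Q_g$ converges there, and $|Q_g|\le M_g(|z|,|u|)=O(\omega_g(2/\varrho)^{5g})$.

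Integrate from $\varrho$ along the circle $|\xi|=\varrho$, and then radially. For $|\xi|\le\varrho/4$, the radial error, the arc and the initial value are all $O(\omega_gg^{-1}|\xi|^{6-5g})$.
\end{proof}

\subsection{Exceptional quadrangulations}

Call a quadrangulation \emph{exceptional} if it contains either
\begin{itemize}
\item a non-contractible cycle of length $2$ or $4$, or
\item for some $h\ge1$, a one-face submap of genus $h$ with at most $57h$ edges.
\end{itemize}
Let $Q_g^*$ and $S_g^*$ be the parts of $Q_g$ and $S_g$ that count exceptional quadrangulations.

\begin{lemma}\label{lem:exc}
For real $z$ near $R$ and small $\xi>0$, we have $S_g^*(z,w)=O(\xi\,S_g(z,w))$, uniformly for $g\ge2$.
\end{lemma}

\begin{proof}
A quadrangulation whose core is exceptional is itself exceptional. So $S_g^*(z,w)\le Q_g^*(z,u)$, and it suffices to show that $Q_g^*=O(\xi Q_g)$.

In both cases of the definition we cut the surface. We fill each hole of length $2k$ with a white vertex joined to the $k$ black corners. This multiplies the weight by a factor between $C^{-k}$ and $C^k$.

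Cutting along a short non-contractible cycle produces either a quadrangulation of genus $g-1$ with two marked edges, or two rooted quadrangulations of positive genera adding up to $g$. The operation can be undone from these data and the length of the cycle. Proposition~\ref{prop:maps}, Cauchy's estimate for $\Theta f_{g-1}$, and Lemma~\ref{lem:sigma} bound the contribution by
$$
C\Bigl(\vartheta M_{g-1}+\psum M_iM_j\Bigr)\le C\Bigl(g\,\omega_{g-1}+\psum\omega_i\omega_j\Bigr)\xi^{6-5g}=O(\xi Q_g).
$$

Now cut along a one-face submap $U$ of genus $h$, rooted at a black corner. A regular neighbourhood of $U$ has a single boundary circle. Its complement is therefore connected, of genus $g-h$, with one hole. Fill the hole, and root the result at the new edge leading to the root corner of $U$. This rooted quadrangulation and the rooted map $U$ determine the original quadrangulation.

By Lemma~\ref{lem:crude} there are at most $C^hh!^2$ choices for $U$. The contribution is thus at most $\sum_{h=1}^gC^hh!^2M_{g-h}$. For $1\le h<g$,
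$$
\frac{h!^2\,\omega_{g-h}}{\omega_g/g}\le C\binom gh^{-2}\frac{g^4}{(g-h)^3}\le C(h+1)^3.
$$
For $h=g$ we use $M_0=O(1)$ and $g!^2=O(\omega_g/g)$. The contribution divided by $Q_g$ is then at most
$$\sum_{1\le h<g}C^h\xi^{5h-2}+C^g\xi^{5g-5}=O(\xi^3).\qedhere$$
\end{proof}

\section{Counting graphs of growing genus asymptotically}\label{sec:graphs}

\subsection{3-connected graphs}

For a rotation system $\Pi$ and a subgraph $X$, we write $\Pi|X$ for the induced rotation system.

\begin{lemma}[Uniqueness of the embedding]\label{lem:rigid}
Let $(G,\Pi)$ be a polyhedral map of genus $g\ge1$ whose quadrangulation is not exceptional. Then $\Pi$ and its mirror image are the only rotation systems of $G$ of genus at most $g$.
\end{lemma}

\begin{proof}
Suppose that $\Pi'$ is another one. Call a face of $\Pi$ \emph{kept} if its boundary cycle, in one direction or the other, bounds a face of $\Pi'$. Otherwise call it \emph{lost}. The remaining faces of $\Pi'$ are \emph{new}.

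Some face is lost, because the facial cycles determine the embedding up to reflection. By Euler's formula there are at least as many new faces as lost faces. For a face $f$ of $\Pi$, let $\cN(f)$ be the union of the boundaries of all faces of $\Pi$ that share a vertex with $f$. It is a connected subgraph.

\medskip\noindent{\bf Claim A.} If $f$ is lost, then $\Pi'|\cN(f)$ has positive genus.

\smallskip\noindent\emph{Proof of the claim.} The cycle $\partial f$ is induced. List the edges leaving it in their cyclic order around $f$. Two consecutive ones lie on a common face $f'$. Removing the vertices of $\partial f$ from $\partial f'$ leaves a path, which contains the outer ends of both edges. These paths cover $\cN(f)-V(\partial f)$, so this graph is connected.

If $\Pi'|\cN(f)$ were planar, one side of $\partial f$ would therefore be a face. Since $\cN(f)$ contains every edge incident with $\partial f$, that face would be a face of $\Pi'$.\qedclaim

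Let $X$ be the union of the graphs $\cN(f)$ over all lost faces $f$.

\medskip\noindent{\bf Claim B.} For some component $X_1$ of $X$, the genus of $\Pi'|X_1$ is at most that of $\Pi|X_1$.

\smallskip\noindent\emph{Proof of the claim.} The new faces cover each edge as many times as the lost faces do. So the lost faces are faces of $\Pi|X$, the new faces are faces of $\Pi'|X$, and every edge outside $X$ lies on two kept faces.

The other faces of $\Pi|X$ and of $\Pi'|X$ are traced by one and the same rule. We follow a kept face. Whenever the next edge is not in $X$, we pass to the other kept face containing that edge, and continue with its other edge at the current vertex. Hence $\Pi'|X$ has at least as many faces as $\Pi|X$. Apply Euler's formula to each component.\qedclaim

Choose a maximal family $f_1,\dots,f_k$ of lost faces in $X_1$ such that the graphs $\cN(f_i)$ are vertex-disjoint. Then $k\geq1$. Deleting edges does not increase the total genus of a rotation system. So, by the two claims, $\Pi|X_1$ has genus at least $k$.

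In the quadrangulation, let $U_0$ consist of all edges at the white vertices of the faces that meet a lost face in $X_1$. Each edge of $X_1$ is homotopic to a path of length $2$ in $U_0$. Thus $U_0$ is connected and carries every homology class carried by $X_1$. The genus of a submap is half the rank of the intersection form on the classes it carries. Hence $U_0$ has genus $h\ge k$.

Every vertex of $U_0$ is within distance $3$ of a lost face. By maximality, every lost face in $X_1$ is within distance $6$ of some $f_i$. So $U_0$ has a spanning forest of depth at most $9$, rooted at $f_1,\dots,f_k$. Add $k-1$ edges to make it a spanning tree.

The edges of $U_0$ outside this tree contain a spanning tree of the dual of $U_0$. Deleting the latter leaves a one-face submap of genus $h$. It consists of the forest and $k-1+2h\le3h$ further edges.

Now delete leaves repeatedly, which changes neither the genus nor the number of faces. What remains lies in the union of the further edges and the forest paths from their ends to the roots. It has at most $3h(1+2\cdot9)=57h$ edges. The quadrangulation is therefore exceptional, a contradiction.
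\end{proof}

Let $T_g(z,w)$ count, by vertices and edges, the non-planar 3-connected graphs that have a polyhedral embedding in $\SS_g$. A non-trivial automorphism of a polyhedral map moves some vertex, so the weight $1/|\mathrm{Aut}|$ amounts to labelling the vertices. Each graph counted by $T_g$ gives at least two labelled maps, which are mirror images.

By Lemma~\ref{lem:rigid}, the maps counted by $S_g-S_g^*$ form mirror pairs whose graphs are distinct and have genus exactly $g$. Hence
\begin{equation}\label{eq:T}
\tfrac12(S_g-S_g^*)\preceq T_g\preceq\tfrac12S_g.
\end{equation}

\subsection{Arbitrary graphs}

Let $A_g(x)=\sum_na_n^{(g)}x^n/n!$. Call a graph \emph{standard} if it has exactly one non-planar 3-connected component, and that component is counted by $T_g$.

By Tutte's decomposition, a standard graph is obtained from that component in a unique way: we replace edges by networks, attach a rooted connected planar graph at every vertex, and add planar components (see \cite[Section 4.2]{CFGMN}). These operations preserve the genus. Standard graphs are thus embeddable in $\SS_g$, and they are counted by $G_0\,T_g(F,D(F))$.

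Let $E_g(x)$ count the other graphs embeddable in $\SS_g$, and put
$$W_g=\tfrac12G_0\,S_g(F,D(F)),\qquad V_g=\tfrac12G_0\,S_g^*(F,D(F)).$$
Then~\eqref{eq:T} gives
\begin{equation}\label{eq:sandwich}
W_g-V_g\preceq A_g\preceq W_g+E_g.
\end{equation}

\begin{lemma}[The main term]\label{lem:W}
There are $\xi_1>0$ and a function $\lambda$ such that the series $W_g$, for $g\ge2$, satisfy the hypotheses of Lemma~\ref{lem:transfer} with
$$\beta=\tfrac52(g-1),\qquad b=b_g=\frac{e^\nu\,\omega_g}{120(g-1)}\,\xi_1^{5-5g}.$$
Moreover $V_g(x)=O(\sqrt y\,W_g(x))$ for small $y>0$.
\end{lemma}

\begin{proof}
By~\eqref{eq:ell}, the function $\Omega=\sqrt{\log(w_c(z)/w)}$ is $\zeta$ times a unit. Take $z=F(x)$ and $w=D(z)$. By~\eqref{eq:planar} and~\eqref{eq:wc},
\begin{equation}\label{eq:path}
\Omega^2=\Bigl(\tfrac23(1-\hr)-\frac{D_2}{D_0}\Bigr)Z^2-\frac{D_3}{D_0}Z^3+\cdots,\qquad Z^2=-\frac{F_2}Ry-\frac{F_3}Ry^{3/2}+\cdots,
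\end{equation}
where $\hr$ is evaluated at $(z,\zeta)=(R,0)$. Both leading coefficients are positive. Along this path we can therefore write
$$\xi=\xi_1\sqrt y\,e^{-\lambda(\sqrt y)},$$
with $\xi_1>0$, $\lambda$ real analytic and $\lambda(0)=0$.

For small $y>0$ we have $w<w_c(z)$, so $W_g=\frac12G_0Q_g$ is finite. As $W_g$ has non-negative coefficients, it converges for $|x|<\rho$. The identity extends to small complex $y$ with $\Re y>0$. Now Corollary~\ref{cor:Q} gives (a), and Lemma~\ref{lem:exc} gives the bound on $V_g$.

The coefficients of $F$ are positive. So on the set $\Re y\ge0$, $\varepsilon\le|\Im y|\le\pi$, we have $|F|\le F(x_1)$ for some fixed $x_1<\rho$, which we may take close to $\rho$. On this set $|W_g|\le CW_g(x_1)$, and (a) at $x_1$ gives (b).
\end{proof}

\begin{lemma}[Non-standard graphs]\label{lem:E}
We have $E_g(x)=O(\sqrt y\,W_g(x))$ for small $y>0$, uniformly for $g\ge2$. Moreover $E_g=G_0K_g(F)$ for a series $K_g$ with non-negative coefficients.
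\end{lemma}

\begin{proof}
Reduce a graph to the union of its non-planar blocks and of all blocks lying between two of them in the block forest. The graph is recovered uniquely by attaching a rooted connected planar graph at each vertex and adding planar components. This affects neither embeddability nor being standard, which proves the second assertion.

Next, every graph counted by $E_g$ has an embedding in $\SS_g$, not necessarily cellular, in which some non-contractible simple closed curve meets it in $k\le2$ points, all of them vertices. Indeed:
\begin{itemize}
\item If its genus is less than $g$, add a handle inside a face.
\item If it has two non-planar components, use the additivity of the genus over components (see \cite[Section 4.4]{MT}).
\item Otherwise it has a single non-planar component, of genus $g$. Robertson and Vitray~\cite{RV} (see \cite[Theorem 4.1]{CFGMN}) proved that such a component is standard if it embeds in $\SS_g$ with face-width at least $3$.
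\end{itemize}

Cut along the curve, splitting the $k$ vertices, and cap the two holes. If $k=2$, join the two copies on each side through the cap, unless they are already adjacent. We obtain a simple graph on $\SS_{g-1}$, or two simple graphs on $\SS_i$ and $\SS_j$ with $i,j\geq1$ and $i+j=g$.

On each side we record a mark: nothing, a vertex, or a directed edge together with a bit telling whether it was added. The marks allow us to undo the operation. The $k$ additional labelled vertices only change the series by a factor $x^k$.

A graph with $n$ vertices on $\SS_h$ has at most $3n+6h$ edges, hence $O(n+h)$ possible marks. Writing $A_h^{[l]}(x)=\sum_n(n+h)^la_n^{(h)}x^n/n!$, we get
\begin{equation}\label{eq:cut}
E_g(x)\le C\Bigl(A_{g-1}^{[2]}(x)+\psum A_i^{[1]}(x)A_j^{[1]}(x)\Bigr).
\end{equation}

We now prove by induction on $g\ge2$ that
\begin{equation}\label{eq:ind}
A_g(x)\le\Lambda\,\omega_gg^{-1}\xi^{5-5g}\qquad(0<y\le y_1),
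\end{equation}
for constants $\Lambda\ge1$ and $y_1$ to be chosen. The constants $C$ below do not depend on them.

Let $2\le h<g$ and $l\in\{1,2\}$. We have $(n+h)^l\le C(h/y)^le^{ny/(2h)}$. Also, replacing $y$ by $y(1-1/(2h))$ changes $\xi^{5-5h}$ by a bounded factor. Since $\xi^2\asymp y$, the induction hypothesis gives
$$A_h^{[l]}(x)\le C\Lambda\,h^{l-1}\omega_h\,\xi^{5-5h-2l}.$$
This bound also holds for $h=1$, because $a_n^{(1)}=O(\gamma^nn!/n)$ by~\eqref{eq:fixed}. So~\eqref{eq:cut} and Lemma~\ref{lem:sigma} give
$$E_g(x)\le C\Lambda^2\Bigl(g\,\omega_{g-1}+\psum\omega_i\omega_j\Bigr)\xi^{6-5g}\le C_2\Lambda^2\xi\cdot\omega_gg^{-1}\xi^{5-5g}.$$
By Lemma~\ref{lem:W} we have $W_g(x)\asymp\omega_gg^{-1}\xi^{5-5g}$; let $C_3$ be the constant in the upper bound. Take $\Lambda=C_3+1$, and $y_1$ so small that $C_2\Lambda^2\xi\le1$. Then~\eqref{eq:ind} follows from~\eqref{eq:sandwich}, and the last display proves the lemma.
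\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:transfer} to $W_g$. It provides a point $x_0$ with $y_0\asymp g/n$ and
$$[x^n]W_g\asymp\sqrt g\,n^{-1}x_0^{-n}W_g(x_0).$$
Both $V_g$ and $E_g$ have the form required by Lemma~\ref{lem:smooth}, and both are $O(\sqrt{y_0}\,W_g)$ at $x_0$. Therefore
\begin{equation}\label{eq:err}
\frac{[x^n](V_g+E_g)}{[x^n]W_g}\le C\sqrt{\frac gn}\cdot\frac n{\sqrt g}\Bigl(\frac{g^{1/4}}{n^{3/4}}+\frac1{n^{2/3}}\Bigr)=C\Bigl(\Bigl(\frac gn\Bigr)^{1/4}+n^{-1/6}\Bigr).
\end{equation}
Set $\Phi(\tau)=\frac52\Psi(\sqrt{5/2}\,\tau)$. Then $\beta\Psi(\sqrt{\beta/n})=g\Phi(\sqrt{g/n})+O(\sqrt{g/n})$. By~\eqref{eq:sandwich}, the formula of the theorem holds with
\begin{equation}\label{eq:cg}
c^{(g)}=\frac{e^\nu\,\sigma_g\,\xi_1^{5-5g}}{120\,(g-1)(5g-3)\,\Gamma\bigl(\frac52(g-1)\bigr)}.
\end{equation}
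Letting $n\to\infty$ with $g$ fixed shows that this is the constant of~\eqref{eq:fixed}. Lemma~\ref{lem:sigma} and Stirling's formula give $c^{(g)}\sim c(B/g)^{g/2}$, with $B=\frac{32}5e\,\xi_1^{-10}$.

It remains to compute $\Phi'(0)=2(5/2)^{3/2}\lambda'(0)$. From \eqref{eq:param}, \eqref{eq:ell} and \eqref{eq:xi},
$$
\partial_\zeta\bigl(\tfrac25\xi^{5/2}\bigr)=m\,\ell^{3/2},\qquad\partial_\zeta\Omega^2=\ell,\qquad\text{where}\quad m=\frac{\sqrt z}{2(1+r+s)^2}\sqrt{\frac{(1+r)(1+s)}{rs\,\hr\hs}}.
$$
We have $\partial_\zeta\hr=\frac13\hr(1-\hr)(1+2\hr)$, and likewise for $\hs$. At $\zeta=0$ we have $\hr+\hs=\frac12$ and $\partial_\eta(r+s)=(1+r+s)/3$. Writing $t$ for the value of $\hr\hs$ at $\zeta=0$, we find
$$
\ell=\frac{1+2t}9\,\zeta\Bigl(1+\bigl(\tfrac1{12}+\tfrac53t\bigr)\zeta+\cdots\Bigr),\qquad m=m_0\Bigl(1+\bigl(\tfrac7{12}-\tfrac23t\bigr)\zeta+\cdots\Bigr).
$$
After integration, $\xi$ is proportional to $\zeta\bigl(1+(\frac{17}{84}+\frac{11}{21}t)\zeta+\cdots\bigr)$, and hence to
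$$\Omega\Bigl(1+\frac{11-2t}{63}\sqrt{\frac{18}{1+2t}}\;\Omega+\cdots\Bigr).$$
Along our path $z=R+O(y)$, so at this order we may take $z=R$. The equation
$$R=\frac{(1+2\hr)(1-2\hr)^3}{16(1-\hr)\hr^3}$$
gives $\hr\approx0.38513$ and $t\approx0.04424$. The coefficient of $\Omega$ inside the bracket is then $\approx0.7043$. The explicit formulas of~\cite{GN} give
$$D_0\approx1.0942,\quad D_2\approx-0.1375,\quad D_3\approx0.0543,\quad F_2/R\approx-1.0419,\quad F_3/R\approx0.00025.$$
So~\eqref{eq:path} becomes $\Omega\approx0.7470\sqrt y\,(1-0.0474\sqrt y+\cdots)$. Hence
$$\lambda'(0)\approx-(0.7043\cdot0.7470-0.0474)\approx-0.479,\qquad\varphi\approx3.78.$$
The leading terms of the same expansions give $\xi_1^5\approx1.397\cdot10^{-3}$, so that $B\approx8.9\cdot10^6$.
\end{proof}

\paragraph{Remark.} For fixed $g$, an explicit expression for $c^{(g)}$ was already obtained in~\cite{BG}. As a check on our normalizations, put $g=0$ and $\sigma_0=-1$ formally in~\eqref{eq:cg}. The result is $4.26\cdot10^{-6}$, which is the planar constant of~\cite{GN}.

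\begin{proof}[Proof of Corollary~\ref{cor:main}]
We may assume that $\delta$ is so small that $\Phi(\tau)\le-\varphi\tau/2$ on $[0,\sqrt\delta]$. We also have
$$g\Phi(\sqrt{g/n})=-\varphi g^{3/2}n^{-1/2}+O(g^2/n).$$
These two facts give (i). Parts (ii) and (iii) follow from
$$\log\frac{a_n^{(g)}}{n!}=n\log\gamma+2g\log n+\frac g2\log\frac{Bn}g+g\Phi(\sqrt{g/n})+O(\log n).\qedhere$$
\end{proof}

\section{Random graphs of growing genus}\label{sec:random}

The proof also describes a typical graph. The following statement extends results of~\cite{CFGMN} for fixed genus.

\begin{theorem}
Let $2\le g=o(n)$, and choose a graph uniformly among those on $n$ vertices that embed in $\SS_g$. With probability tending to $1$, it has genus exactly $g$ and a single non-planar 3-connected component, whose embedding in $\SS_g$ is unique up to reflection. Its number of connected components converges in law to $1+\mathrm{Poisson}(\nu)$, where $\nu\approx0.03744$.
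\end{theorem}

\begin{proof}
By Lemma~\ref{lem:rigid}, the series $W_g-V_g$ counts graphs with the properties of the first assertion. By~\eqref{eq:sandwich} and~\eqref{eq:err}, they form a proportion $1-o(1)$ of all the graphs considered.

Those with exactly $k$ planar components are counted by replacing the factor $G_0$ with $C_0^k/k!$. In $W_g$, this preserves the hypotheses of Lemma~\ref{lem:transfer} and multiplies $b_g$ by $e^{-\nu}\nu^k/k!$. In $V_g$, it can only decrease the coefficients. So the probability of having $k+1$ components tends to $e^{-\nu}\nu^k/k!$.
\end{proof}

\end{document}
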